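\documentclass[10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\vecdisc}{vecdisc}
\DeclareMathOperator{\hvecdisc}{hvecdisc}
\DeclareMathOperator{\specLB}{specLB}
\DeclareMathOperator{\detLB}{detLB}
\DeclareMathOperator{\tr}{tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title{Small Width Ellipsoids Give an Essentially Optimal\\ Approximation to Hereditary Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{hereditary discrepancy} of a matrix is the largest discrepancy of any set of its columns. Nikolov and Talwar (2013) used ellipsoids of small width to approximate it within $O(\log^{3/2} n)$, and its vector relaxation within $O(\log n)$. They asked whether these ratios can be improved. We prove nearly matching lower bounds. Unless $\mathsf{NP}$ has randomized subexponential time algorithms, neither ratio can be improved by more than a factor $(\log\log\log n)^{O(1)}$. Unless $\mathsf{NP}$ has randomized algorithms running in time $N^{(\log\log N)^{O(1)}}$, neither can be improved by more than $(\log\log n)^{O(1)}$. If the Sliding Scale Conjecture also holds, then both ratios are optimal up to a constant. The same is true of the $O(\log n)$-approximation to the determinant lower bound.
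\end{abstract}

\section{Introduction}

A recurring task in combinatorics and algorithm design is to split a collection of vectors into two parts with nearly equal sums. For an $m\times n$ matrix $A$, the best achievable error is the discrepancy $\disc(A)=\min_{x\in\{-1,1\}^n}\|Ax\|_\infty$. The hereditary discrepancy is $\herdisc(A)=\max_{S\subseteq[n]}\disc(A|_S)$, where $A|_S$ consists of the columns in $S$. Lov\'asz, Spencer and Vesztergombi~\cite{LSV} showed that it controls the error of rounding fractional solutions of linear systems.

Two lower bounds on $\herdisc$ are widely used. The hereditary vector discrepancy $\hvecdisc(A)$ is defined in the same way, with unit vectors in place of signs and the Euclidean norm in place of the absolute value. The determinant lower bound $\detLB(A)$ is the maximum of $|\det B|^{1/k}$ over all $k$ and all $k\times k$ submatrices $B$.

Discrepancy admits no useful approximation unless $\mathsf{P}=\mathsf{NP}$~\cite{CNN}. Hereditary discrepancy does. After a first polylogarithmic approximation in~\cite{NTZ}, Nikolov and Talwar proved the following by computing the smallest $\ell_\infty$ width of an ellipsoid that contains the columns of $A$.

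\begin{theorem}[\cite{NT}]\label{thm:nt}
In polynomial time, $\herdisc(A)$ can be approximated within $O(\log^{3/2}m)$, and $\hvecdisc(A)$ within $O(\log m)$.
\end{theorem}

The same width approximates $\detLB(A)$ within $O(\log m)$~\cite{MNT}. For square matrices these are still the best known ratios; see the monograph~\cite{BN}. Nikolov and Talwar asked whether they can be improved, and conjectured that no constant ratio is possible.

\paragraph{Our Results and Techniques.}
We show that Theorem~\ref{thm:nt} is essentially the best possible. Below, $N$ is the size of a 3SAT formula.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, in each of the following cases, no randomized polynomial time algorithm approximates $\herdisc$ on $n\times n$ matrices within $(\log^{3/2}n)/\rho(n)$, and none approximates $\hvecdisc$ or $\detLB$ within $(\log n)/\rho(n)$.
\begin{enumerate}
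\item[(a)] $\rho(n)=(\log\log n)^C$, if 3SAT has no randomized algorithm running in time $N^{(\log\log N)^{O(1)}}$.
\item[(b)] $\rho(n)=(\log\log\log n)^C$, if for some $\varepsilon>0$ 3SAT has no randomized algorithm running in time $2^{O(N^\varepsilon)}$.
\item[(c)] $\rho(n)=C$, if the Sliding Scale Conjecture holds and 3SAT has no randomized algorithm running in time $N^{O(\log\log N)}$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) assume only that 3SAT is hard. Optimality up to a constant, in part (c), also needs the conjecture of~\cite{BGLR}, which we state in Section~\ref{sec:pcp}. We do not know how to remove it. All three parts come from one reduction, whose only loss is polynomial in the number of queries of a PCP with error $1/N$.

\begin{theorem}\label{thm:reduction}
Suppose that 3SAT has a $q$-query PCP in the sense of Definition~\ref{def:pcp}, with $q\le(\log N)^{1/3}$. There is a constant $C_0$ such that, for any integer $T\ge C_0q^6\log\log N$, a randomized algorithm running in time $N^{O(qT)}$ maps a formula to a rational $n\times n$ matrix $A$ with $\log n=\Theta(qT\log N)$. For large $N$, the following holds with probability at least $0.9$.
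\begin{itemize}
\item If the formula is unsatisfiable, then $\herdisc(A)=O(1)$.
\item If it is satisfiable, then $\herdisc(A)=\Omega\big((q^{-3}\log n)^{3/2}\big)$, and both $\hvecdisc(A)$ and $\detLB(A)$ are $\Omega(q^{-3}\log n)$.
\end{itemize}
\end{theorem}

The matrix is built from binary trees of depth $L\approx q^{-3}\log n$. Each node owns a block of Gaussian rows. A row of $A$ is a signed sum of $L$ such rows, taken along a root-to-leaf path. A set of columns puts a \emph{load} on every node, namely the variance of the node's rows under a fixed coloring.

A satisfying assignment yields a set whose load stays at about $L$ along entire paths. Each node on such a path contributes about $\sqrt L$, for a total of $L^{3/2}$. If the formula is unsatisfiable, then for \emph{every} set of columns the load roughly halves at each step down a typical path. Nodes of small load contribute little. Nodes of large load meet so many columns that their rows can be balanced almost exactly. Only the few levels where the load is close to $1$ matter, and the total is $O(1)$.

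The difficulty is to produce these colorings. Iterating partial colorings would incur a new error at every level, so we find a full coloring in one step, by the second moment method. The resulting success probability is far too small for a union bound over all sets of columns. We therefore show that the good colorings are, on average, nearly orthogonal. By Gaussian concentration, one of them then survives, up to a small defect, for every set of columns. We repair the defect by convex duality.

\paragraph{Comparison with Related Works.}
The strongest published hardness result for $\herdisc$ that we know of is $\mathsf{NP}$-hardness for factors below $2$~\cite{AGH}. Matou\v{s}ek, Nikolov and Talwar~\cite{MNT} showed that the analysis of the ellipsoid bound is tight, which does not constrain other algorithms. Jiang and Reis~\cite{JR} proved that $\herdisc(A)=O(\sqrt{\log m\log n})\detLB(A)$, and proposed to improve Theorem~\ref{thm:nt} by approximating $\detLB$ within a constant. Theorem~\ref{thm:main} rules this out under its hypotheses. We do not use the Exponential Time Hypothesis, which was recently refuted. The hypothesis in (b) is weaker than the randomized form of the replacement adopted in~\cite{MIT,Man}.

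Several ingredients have precedents. Signed paths in trees appear in the discrepancy lower bounds of Kunisky~\cite{Kun} and of Li and Nikolov~\cite{LN}. The second moment method was applied to the discrepancy of i.i.d.\ Gaussian matrices in~\cite{APZ,TMR}, and boosting a weak second moment bound by concentration goes back to Frieze~\cite{Fri}. Section~\ref{sec:lists} uses a product with discarded coordinates, in the spirit of Feige and Kilian~\cite{FK}, and an entropy argument in the tradition of parallel repetition~\cite{Raz}. Manurangsi~\cite{Man} used a related graph on partial assignments for densest subgraph. The passage from sets to quadratic forms in Lemma~\ref{lm:spectral} is in the spirit of~\cite{BL}.

\section{Preliminaries}

Logarithms and entropies $H(\cdot)$ are in base $2$. We write $\|A\|_2$ for the spectral norm, $\|A\|_{HS}$ for the Hilbert--Schmidt norm, and $\sigma_{\min}(A)=\min_{\|x\|_2=1}\|Ax\|_2$.

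\subsection{Spectral Lower Bounds}

Following~\cite{NT}, let $\specLB(A)$ be the maximum of $\sqrt{|S|}\,\sigma_{\min}(P^{1/2}A|_S)$ over column sets $S$ and diagonal matrices $P\succeq0$ of trace $1$. We have
\begin{equation}\label{eq:chain}
\specLB\le\hvecdisc\le\herdisc,\qquad e^{-1/2}\specLB\le\detLB\le2\herdisc .
\end{equation}
The first inequality is from~\cite{NT} and the last from~\cite{LSV}. The third follows from the Cauchy--Binet formula, which gives $\sigma_{\min}(P^{1/2}A|_S)^{2k}\le\detLB(A)^{2k}/k!$ for $k=|S|$. We also use restricted invertibility.

\begin{theorem}[\cite{SS}]\label{thm:ri}
Let $B\neq 0$ have $s$ columns. For every positive integer $k\le\|B\|_{HS}^2/(4\|B\|_2^2)$ there is a set $S$ of $k$ columns with $\sigma_{\min}(B|_S)^2\ge\|B\|_{HS}^2/(4s)$.
\end{theorem}

\subsection{Probabilistically Checkable Proofs}\label{sec:pcp}

\begin{definition}\label{def:pcp}
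A \emph{$q$-query PCP} for 3SAT is a polynomial time map from formulas of size $N$ to lists $\Phi$ of constraints over an alphabet $\Sigma$, with $|\Phi|,|\Sigma|\le N^{O(1)}$. Each constraint is a polynomial time predicate on an ordered tuple of $q=q(N)$ distinct variables. If the formula is satisfiable, some assignment satisfies all constraints. Otherwise, every assignment satisfies at most a $1/N$ fraction.
\end{definition}

\begin{theorem}[\cite{DHK}]\label{thm:dhk}
3SAT has a $q$-query PCP with $q=(\log\log N)^{O(1)}$.
\end{theorem}

An error $N^{-\Omega(1)}$ is reduced to $1/N$ by a constant number of sequential repetitions, and dummy variables make the queries distinct. The Sliding Scale Conjecture~\cite{BGLR}, in the case that we need, says that one can take $q=O(1)$.

\subsection{Probability}

Besides Bernstein's inequality and the Paley--Zygmund inequality, we use four standard facts.

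\begin{enumerate}
\item[(F1)] \cite{Mar} If $\nu$ is a product distribution on strings of length $T$, then any distribution $\nu'$ can be coupled with $\nu$ so that the expected Hamming distance is at most $\sqrt{T\,\mathrm{KL}(\nu'\|\nu)/2}$. Here the divergence is in nats.
\item[(F2)] \cite{Led} If $\gamma$ is the standard Gaussian measure and $\mathcal E$ is a Borel set, then the points at distance at least $t$ from $\mathcal E$ have measure at most $e^{-t^2/4}/\gamma(\mathcal E)$.
\item[(F3)] \cite{BvH} Let $B$ have $s$ columns and independent centered Gaussian entries of variance at most $\sigma_*^2$. If the variances in each row and each column sum to at most $\sigma^2$, then $\E\|B\|_2=O(\sigma+\sigma_*\sqrt{\log 2s})$.
\item[(F4)] (Symmetrization and contraction~\cite{LT}.) Let $c_1,\dots,c_M$ be independent centered Gaussian vectors, let $\Xi$ be a bounded set, and let $\psi$ be $b$-Lipschitz. Then
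\[
\E\sup_{\xi\in\Xi}\sum_k\big(\psi(\langle c_k,\xi\rangle)-\E\psi(\langle c_k,\xi\rangle)\big)\le2b\,\E\sup_{\xi\in\Xi}\Big\langle\sum_kc_k,\xi\Big\rangle .
\]
\end{enumerate}

\section{List Systems}\label{sec:lists}

We first turn a PCP into a dense subgraph problem.

\begin{definition}
A \emph{list system} is a bipartite graph between a set $J$ of \emph{types} and a set $U$ of \emph{items}, in which every type has exactly $D$ neighbors. The items are partitioned into \emph{groups}, and each group $g$ has a positive integer $\Lambda_g$. We write $\Lambda_u=\Lambda_g$ for $u\in g$. The \emph{size} of the system is the maximum of $|J|$, $|U|$ and the $\Lambda_g$. For $\theta\in[0,1]^J$, let $F_\theta(u)=\sum_{j\sim u}\theta_j$.
\begin{itemize}
\item The system is \emph{complete} if there is a nonempty $J^*\subseteq J$ whose neighbors include at most one item from each group, and each such neighbor $u$ is adjacent to exactly $\Lambda_u$ types in $J^*$.
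\item It is \emph{$(R,\delta)$-sound} if
\[
\sum_{u\in W}F_\theta(u)\le\delta D\|\theta\|_1
\]
for every $\theta\in[0,1]^J$ and every set $W$ that has at most $R$ items in each group and satisfies $F_\theta(u)\ge\Lambda_u/R$ for all $u\in W$.
\end{itemize}
\end{definition}

Note that $\sum_{u\in U}F_\theta(u)=D\|\theta\|_1$. Soundness is preserved when $R$ decreases or $\delta$ increases.

\subsection{List Systems from PCPs}

\begin{lemma}\label{lm:pcp}
Given a $q$-query PCP with $q\le(\log N)^{1/3}$, a formula of large size $N$, and an integer $T\geq1$, we can construct a list system in time $N^{O(qT)}$, of size $N^{O(qT)}$. It is complete if the formula is satisfiable. Otherwise it is $(R,\delta)$-sound, with
\[
\log R=\frac{T\log N}{16(q+1)^2},\qquad \delta=e^{-\Omega(T/q^6)} .
\]
\end{lemma}
\begin{proof}
A \emph{configuration} is a pair $(c,\sigma)$, where $c\in\Phi$ is a constraint on variables $(v_1,\dots,v_q)$ and $\sigma\in\Sigma^q$ satisfies it. A type is a sequence of $T$ configurations. An item is a sequence of $T$ entries. Each entry is either $\bot$ or a triple $(i,v,b)$, where $v$ is the $i$-th variable of some constraint and $b\in\Sigma$. Two items are in the same group if they agree after all the values $b$ are erased.

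A \emph{pattern} $\pi\in\{0,\dots,q\}^T$ maps a type $j$ to an item $\pi(j)$. The $t$-th entry of this item is $\bot$ if $\pi_t=0$. It is the triple $(i,v_i,\sigma_i)$ of the $t$-th configuration if $\pi_t=i\ge1$. The neighbors of $j$ are the $D=(q+1)^T$ items $\pi(j)$. Put $\Lambda(\bot)=|\Phi|$, let $\Lambda(i,v,b)$ be the number of constraints whose $i$-th variable is $v$, and set $\Lambda_u=\prod_t\Lambda(u_t)$. The types consistent with a satisfying assignment witness completeness.

For soundness, choose $B=O(q)$ with $|\Phi||\Sigma|^q\le N^B$. Set $\eta=1/(32(q+1)^2B)$ and $\delta=e^{-2\eta^2T}$. Suppose that $\theta$ and $W$ violate soundness. We will find an assignment satisfying more than a $1/N$ fraction of $\Phi$.

Sample $j$ with probability proportional to $\theta_j$, sample $\pi$ uniformly, and let $u=\pi(j)$ have group $g$. The event $u\in W$ has probability more than $\delta$. From now on we condition on it. Since $\Pr[j\mid u]=\theta_j/F_\theta(u)\le R/\Lambda_u$, we have
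\[
H(u\mid g)\le\log R,\qquad H(j\mid u)\ge\E\log\Lambda_u-\log R .
\]

We next make the pattern independent of the type again. By the chain rule, the divergence of the law of $\pi$ given $j$ from the uniform law is at most $\ln(1/\delta)$ on average. Apply (F1) for each $j$, and then Jensen's inequality. This gives a uniform pattern $\pi'$, independent of $j$, whose expected Hamming distance from $\pi$ is at most $\eta T$. Let $u'=\pi'(j)$ have group $g'$, and put $\zeta=\log(q+1)+\eta B\log N$. Given $u$, the item $u'$ is specified by $\pi'$ and its entries at the positions where the patterns differ. Hence $H(u'\mid u)\le\zeta T$. In the same way $H(g\mid g')\le\zeta T$ and $\E|\log\Lambda_u-\log\Lambda_{u'}|\le\zeta T$. Now
\[
H(u'\mid g')\le H(g\mid g')+H(u\mid g)+H(u'\mid u),\qquad H(j\mid u)\le H(u'\mid u)+H(j\mid u').
\]
With $\omega=(\log R)/T+2\zeta$, it follows that
\begin{equation}\label{eq:entropies}
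H(u'\mid g')\le\omega T,\qquad H(j\mid u')\ge\E\log\Lambda_{u'}-\omega T .
\end{equation}

Pick $t\in[T]$ uniformly and independently. Let $Y$ consist of $t$ and all entries of $u'$ except the $t$-th. Let $(c,\sigma)$ be the $t$-th configuration of $j$, with variables $v_1,\dots,v_q$. Then $\pi'_t$ is uniform and independent of $(Y,c,\sigma)$. Define
\[
\beta=\sum_{i=1}^qH(\sigma_i\mid v_i,Y),\qquad \Delta=\log|\Phi|-H(c\mid Y).
\]
By the chain rule, and because conditioning reduces entropy,
\[
H(u'\mid g')\ge T\,H(u'_t\mid g'_t,Y)=\frac{T\beta}{q+1}.
\]
So $\beta\le(q+1)\omega$. By subadditivity,
\[
\frac1TH(j\mid u')\le H(c\mid Y,u'_t)+H(\sigma\mid c,Y)\le\E\log\Lambda(u'_t)-\frac{\Delta}{q+1}+\beta .
\]
The last step uses that $c$ has at most $\Lambda(u'_t)$ possible values when $\pi'_t\ge1$, and has entropy $\log|\Phi|-\Delta$ when $\pi'_t=0$. Comparing with \eqref{eq:entropies} gives $\Delta\le(q+1)(\beta+\omega)$. Therefore
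\[
\beta+\Delta\le2(q+1)^2\omega=\tfrac14\log N+4(q+1)^2\log(q+1).
\]

Fix a value of $Y$ for which the same bound holds conditionally. Let $Q$ be the conditional law of $(c,\sigma)$, and let $\beta,\Delta$ now refer to $Q$. Independently for each variable $v$, pick $i\in[q]$ uniformly and draw the value of $v$ from the law of $\sigma_i$ given $v_i=v$ (arbitrarily, if this law is undefined). Since $Q(c,\sigma)\le Q(c)$, the expected fraction of satisfied constraints is at least
\[
q^{-q}\,\E_Q\frac{\prod_iQ(\sigma_i\mid v_i)}{|\Phi|\,Q(c)}\ \ge\ q^{-q}2^{-\beta-\Delta}\ \ge\ N^{-1/4-o(1)}\ >\ \frac1N,
\]
where the first inequality is Jensen's.
\end{proof}

\subsection{A Spectral Form of Soundness}

For $w\in\R^J$, let $\|w\|_\theta^2=\sum_j\theta_jw_j^2$. Let $r_u=F_\theta(u)^{-1}\sum_{j\sim u}\theta_jw_j$ be the average of $w$ at the item $u$, with $r_u=0$ if $F_\theta(u)=0$. By Jensen's inequality,
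\begin{equation}\label{eq:jensen}
\sum_{u\in U}F_\theta(u)r_u^2\le D\|w\|_\theta^2 .
\end{equation}
Soundness gives a much better bound on short lists.

\begin{lemma}\label{lm:spectral}
Let the system be $(R,\delta)$-sound. Let $W$ have at most $R$ items in each group, and suppose $F_\theta(u)\ge\Lambda_u/(\delta R)$ for all $u\in W$. Then $\sum_{u\in W}F_\theta(u)r_u^2\le4\delta D\|w\|_\theta^2$ for all $w\in\R^J$.
\end{lemma}
\begin{proof}
We may assume $w\ge0$. Let $J'\subseteq J$ and $W'\subseteq W$, and let $\theta'$ be $\theta$ with the entries outside $J'$ set to zero. Soundness for $\theta'$ applies to the items of $W'$ with $F_{\theta'}(u)\ge\delta F_\theta(u)$. Bounding the other items directly, we get
\[
\sum_{u\in W'}F_{\theta'}(u)\le\delta\Big(D\sum_{j\in J'}\theta_j+\sum_{u\in W'}F_\theta(u)\Big).
\]
For $y\in\R^W$ with $y\geq0$, put $Z=D\|w\|_\theta^2+\sum_{u\in W}F_\theta(u)y_u^2$. Take $J'=\{j:w_j^2>s\}$ and $W'=\{u:y_u^2>s\}$, and integrate over $s>0$. With sums over the edges $j\sim u$ with $u\in W$, this gives $\sum\theta_j\min(w_j,y_u)^2\le\delta Z$. Clearly $\sum\theta_j\max(w_j,y_u)^2\le Z$. By Cauchy--Schwarz,
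\[
\sum_{u\in W}F_\theta(u)r_uy_u=\sum\theta_jw_jy_u\le\sqrt\delta\,Z .
\]
Substituting $y_u=r_u/(2\sqrt\delta)$ proves the lemma.
\end{proof}

\section{The Matrix of a List System}\label{sec:matrix}

In Sections~\ref{sec:matrix}--\ref{sec:lb} we fix a list system of size at most $n_0$, with $J\ne\emptyset$, and a large integer $L$ with $2^{3L}\le n_0\le2^{L^2}$.

Let $\cH$ be a $3$-wise independent family of maps $U\to\{0,1\}^L$ with $|\cH|\le8n_0^3$. For example, embed $U$ in a field of order $2^k$ with $n_0\le2^k<2n_0$, and take the first $L$ bits of the polynomials of degree at most $2$. For every group $g$ and every $h\in\cH$, create $\Lambda_g$ copies of the complete binary tree of depth $L$. A \emph{node} is a vertex of one of these trees other than the root. If the node $f$ belongs to $(g,h)$ and is reached from the root by the string $b$, define
\[
U_f=\{u\in g:\ h(u)\text{ begins with }b\},\qquad p_{fj}=\frac{|\{u\in U_f:u\sim j\}|}{D|\cH|\Lambda_g}.
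\]
For each type $j$ and each depth, the numbers $p_{fj}$ over all nodes of that depth sum to $1$.

Let $d=n_0^{C_1}$ for a large absolute constant $C_1$. Put $\lambda_0=\lfloor L/2\rfloor$ and $M=\lambda_0D|\cH|d$. The random matrix $G$ has $d$ rows $(f,i)$ for each node $f$, and $M$ columns for each type, so $n_1=M|J|$ columns in all. Its entries are independent. The entry in row $(f,i)$ and a column of type $j$ has law $N(0,p_{fj}/d)$.

The matrix $A$ has the same columns as $G$. It has one row for each root-to-leaf path $(f_1,\dots,f_L)$, each $i\in[d]$, and each $\alpha\in\{-1,1\}^L$. This row is $\sum_\ell\alpha_\ell G_{(f_\ell,i)}$. Hence
\begin{equation}\label{eq:norm}
\|Ax\|_\infty=\max_{(f_1,\dots,f_L),\ i}\ \sum_{\ell=1}^L|(Gx)_{f_\ell,i}| .
\end{equation}
Both dimensions of $A$ are $n_0^{O(1)}$.

For a set $S$ of columns, let $S_j$ be its columns of type $j$. Put $\theta_j=|S_j|/M$ and $\mu(u)=\lambda_0F_\theta(u)/\Lambda_u$. We call $\mu(u)$ the \emph{load} of the item $u$. The load of the node $f$ is
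\begin{equation}\label{eq:load}
\lambda_f=\frac1d\sum_jp_{fj}|S_j|=\sum_{u\in U_f}\mu(u).
\end{equation}
For a fixed coloring $x$ of $S$, the coordinates $(G|_Sx)_{f,i}$ are independent, with laws $N(0,\lambda_f)$.

We write $X\lesssim Y$ if $X\le n_0^{O(1)}Y$ for large $L$, with an exponent that does not depend on $C_1$. The number of nodes, $n_1/d$, $\log d$, and the reciprocals of the nonzero $p_{fj}$ are all $\lesssim1$. We choose $C_1$ so large that each of the finitely many estimates $X\lesssim Y$ below implies $X\le d^{0.001}Y$.

\section{Upper Bounds on Discrepancy}\label{sec:ub}

Throughout this section, the list system is $(2^{3L},L^{-6})$-sound. Our goal is to show that $\herdisc(A)=O(1)$.

\subsection{Tolerances}

We assign to each node a tolerance $\epsilon_f$, which depends on $S$ but not on $G$. For $\lambda_f>0$, define $\kappa_f$ by
\[
\Pr\big[|N(0,\lambda_f)|\le\epsilon_f\big]=\frac1{1+\kappa_f}.
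\]
Sums and products involving $\kappa_f$ range over the nodes of positive load.

\begin{lemma}\label{lm:tolerance}
There is an absolute constant $K$ with the following property. For every set $S$ of columns there are tolerances $\epsilon_f\ge L^{-2}$, whose sum along each root-to-leaf path is at most $4K$, such that for all $w\in\R^J$,
\[
d\sum_f\kappa_fr_f^2\le\frac18\sum_j|S_j|w_j^2,\qquad\text{where } r_f=\frac1{d\lambda_f}\sum_jp_{fj}|S_j|w_j .
\]
\end{lemma}
\begin{proof}
In each group, keep removing an item whose load exceeds $2^{-2L}\max(1,m)$, where $m$ is the total load of the items that remain in the group. Call the removed items \emph{heavy} and the others \emph{light}.

Initially $m\le n_0^3\le2^{3L^2}$. While $m>1$, each removal multiplies $m$ by at most $1-2^{-2L}$. After that, at most $2^{2L}$ more items are removed. So each group has at most $2^{3L}$ heavy items. Each of them satisfies $F_\theta(u)\ge\Lambda_u2^{-2L}/L\ge\Lambda_uL^62^{-3L}$. By Lemma~\ref{lm:spectral},
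\begin{equation}\label{eq:heavy}
\sum_{u\text{ heavy}}F_\theta(u)r_u^2\le4L^{-6}D\|w\|_\theta^2 .
\end{equation}

Let $m_g$ be the total light load of the group $g$. Put $\hat m_g=\max(1,m_g)$ and $\ell_g=\min(L,\log\hat m_g)$. For a node $f$ of depth $\ell$ in a tree of $g$, set
\[
s=|\ell-\ell_g|,\qquad \epsilon_f=\frac K{(1+s)^2}.
\]
For $K\ge4$ these tolerances are at least $L^{-2}$, and they sum to at most $4K$ along each path.

Let $a=\lambda_f/\epsilon_f^2$. If $a\le1$, the fourth moment gives $\Pr[|N(0,a)|>1]\le3a^2$. In all cases, $\Pr[|N(0,a)|\le1]\ge0.68\min(1,a^{-1/2})$. Hence
\[
\kappa_f\le5\min(a^2,a^{1/2})=5\lambda_f\phi_f(\lambda_f),\qquad\text{where }\phi_f(\lambda)=\min\Big(\frac{\lambda}{\epsilon_f^4},\frac1{\epsilon_f\sqrt\lambda}\Big).
\]
Note that $\phi_f\le\epsilon_f^{-2}\le L^4$, and that $\phi_f(\lambda)/\lambda$ is nonincreasing.

Write $\lambda_f=\lambda_f'+\lambda_f''$, where $\lambda'_f$ is the load of the heavy items in $U_f$ and $\lambda''_f$ that of the light ones. We have $\lambda_fr_f=\sum_{u\in U_f}\mu(u)r_u$. Apply Cauchy--Schwarz to the heavy and light parts of this sum separately. By the monotonicity just noted,
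\[
\kappa_fr_f^2\le10\,\phi_f(\lambda_f')\sum_{u\in U_f\text{ heavy}}\mu(u)r_u^2+10\,\phi_f(\lambda_f'')\sum_{u\in U_f\text{ light}}\mu(u)r_u^2 .
\]
For each $h$, an item $u$ lies on one path in each of $\Lambda_u$ trees, and $\Lambda_u\mu(u)=\lambda_0F_\theta(u)$. Summing over $f$ therefore gives
\begin{equation}\label{eq:cost}
\sum_f\kappa_fr_f^2\le10\lambda_0|\cH|\sum_uc_uF_\theta(u)r_u^2 .
\end{equation}
Here $c_u=L^5$ for heavy $u$. For light $u$, we have $c_u=\E_{h\in\cH}\sum_\ell\phi_{f_\ell}(\lambda''_{f_\ell})$, where $(f_\ell)$ is the path of $u$ under $h$.

Fix a light item $u\in g$ and a depth $\ell$, and let $X=\lambda''_{f_\ell}$. The other items of $g$ fall in $U_{f_\ell}$ pairwise independently, each with probability $2^{-\ell}$. Every light item has load at most $2^{-2L}\hat m_g$. Hence
\[
2^{-\ell}m_g\le\E X\le2^{1-\ell}\hat m_g,\qquad \operatorname{Var}X\le2^{-\ell-2L}m_g\hat m_g .
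\]
If $\ell>\ell_g$, then $\hat m_g=2^{\ell_g}$, and so $\E\phi_{f_\ell}(X)\le2^{1-s}(1+s)^8/K^4$. If $\ell\le\ell_g$, then $m_g=\hat m_g\ge2^{\ell_g}$. By Chebyshev's inequality, $X\ge2^{s-1}$ except with probability $2^{2-L}$. So in this case $\E\phi_{f_\ell}(X)\le2^{(1-s)/2}(1+s)^2/K+L^42^{2-L}$. Summing over $\ell$, we get $c_u\le O(1/K)+L^52^{2-L}\le1/100$ for a suitable $K$.

By \eqref{eq:jensen} and \eqref{eq:heavy}, the right side of \eqref{eq:cost} is at most
\[
10\Big(\frac4L+\frac1{100}\Big)\lambda_0|\cH|D\|w\|_\theta^2\le\frac{M}{8d}\|w\|_\theta^2=\frac1{8d}\sum_j|S_j|w_j^2 .\qedhere
\]
\end{proof}

\subsection{The Second Moment}

Fix a nonempty $S$ and its tolerances. Call $x\in\{-1,1\}^S$ \emph{good} for a matrix $G'$ if $|(G'x)_{f,i}|\le\epsilon_f$ for all $f$ and $i$.

\begin{lemma}\label{lm:second}
With probability at least $2^{-n_0/2}/8$, the matrix $G|_S$ has a good coloring, and a uniformly random good coloring $x$ satisfies $\|\E\,xx^T\|_2\lesssim d^{1/2}$.
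\end{lemma}
\begin{proof}
Let $Z$ be the number of good colorings, so that $\E Z=2^{|S|}\prod_f(1+\kappa_f)^{-d}$. Let
\[
Z_2=\sum_{x,x'\text{ good}}\exp\Big(\frac{\langle x,x'\rangle^2}{8|S|}\Big).
\]
For two colorings $x,x'$, let $w_j$ be the average of $x_tx'_t$ over $t\in S_j$, and $w_j=0$ if $S_j=\emptyset$. Then $(G|_Sx)_{f,i}$ and $(G|_Sx')_{f,i}$ have correlation $r_f$, as defined in Lemma~\ref{lm:tolerance}.

Consider two centered jointly Gaussian variables with equal variances and correlation $r$, and a symmetric interval that contains each with probability $p$. Expand the indicator of the interval in Hermite polynomials. Only even degrees occur, and the squared coefficients of positive degree sum to $p-p^2$. So both variables lie in the interval with probability at most $p^2+r^2(p-p^2)\le p^2e^{(1/p-1)r^2}$.

Distinct rows of $G$ are independent, and $\langle x,x'\rangle^2\le|S|\sum_j|S_j|w_j^2$. With $x,x'$ uniform and independent, Lemma~\ref{lm:tolerance} gives
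\[
\frac{\E Z_2}{(\E Z)^2}\le\E\exp\Big(d\sum_f\kappa_fr_f^2+\frac{\langle x,x'\rangle^2}{8|S|}\Big)\le\prod_j\E\,e^{|S_j|w_j^2/4}\le2^{n_0/2}=:b .
\]
The last step holds because a normalized sum $X$ of random signs satisfies $\E e^{X^2/4}=\E e^{Xz/\sqrt2}\le\E e^{z^2/4}=\sqrt2$, where $z$ is an independent standard Gaussian.

Since $Z^2\le Z_2$, the Paley--Zygmund inequality gives $Z\ge\E Z/2$ with probability at least $1/(4b)$. By Markov's inequality, $Z_2>8b^2(\E Z)^2$ with probability at most $1/(8b)$. So with probability at least $1/(8b)$ we have $Z>0$ and $Z_2/Z^2\le32b^2$. In that case, Jensen's inequality for two independent good colorings gives
\[
\|\E\,xx^T\|_{HS}^2=\E\langle x,x'\rangle^2\le8|S|\ln(32b^2)\lesssim d .\qedhere
\]
\end{proof}

\subsection{Coloring All Submatrices}

Call a vector \emph{$S$-supported} if it vanishes on all rows $(f,i)$ with $\lambda_f=0$.

\begin{lemma}\label{lm:defect}
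With probability $1-o(1)$, every nonempty set $S$ has a coloring $x$ with $G|_Sx=y+e$, where $|y_{f,i}|\le\epsilon_f$ for all $f,i$, the vector $e$ is $S$-supported, and $\|e\|_2\le d^{0.26}$.
\end{lemma}
\begin{proof}
Write the entries of $G|_S$ as $\sqrt{p_{fj}/d}$ times independent standard Gaussians. In the space of these standard Gaussians, let $\mathcal E_S$ be the event of Lemma~\ref{lm:second}. By (F2), the distance to $\mathcal E_S$ is less than $\sqrt{8n_1}$ except with probability $8\cdot2^{n_0/2}e^{-2n_1}$. There are at most $2^{n_1}$ sets $S$, and $n_1\ge d$. So with probability $1-o(1)$ this holds for all $S$ at once.

For each $S$ we obtain a matrix $G'$ that satisfies the conclusion of Lemma~\ref{lm:second}, vanishes wherever $p_{fj}=0$, and has $\|G|_S-G'\|_{HS}^2\le8n_1/d\lesssim1$. For a uniformly random coloring $x$ that is good for $G'$,
\[
\E\|(G|_S-G')x\|_2^2\le\|\E\,xx^T\|_2\,\|G|_S-G'\|_{HS}^2\lesssim d^{1/2}.
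\]
Choose $x$ that does at least as well as the average, and put $y=G'x$ and $e=(G|_S-G')x$.
\end{proof}

The defect $e$ may still be large in a few coordinates. The next lemma cancels it with a small fractional correction. Call $S$ \emph{regular} if each $S_j$ is either empty or of size at least $d^{0.99}$.

\begin{lemma}\label{lm:repair}
With probability $1-o(1)$, for every regular $S$ and every $S$-supported $e$ with $\|e\|_2\le d^{0.26}$, there is $v\in\R^S$ with $\|v\|_\infty\le d^{-0.1}$ and $\|G|_Sv-e\|_\infty\le L^{-2}$.
\end{lemma}
\begin{proof}
Fix a type $j$, with columns $c_1,\dots,c_M$. Let $\Xi_j$ be the set of $\xi$ such that $\|\xi\|_1\le d^{0.27}$ and $\operatorname{Var}\langle c_1,\xi\rangle\ge d^{-1.02}$. Put $a=d^{-0.54}$ and $\psi(t)=\max(0,1-|t|/(2a))$. For $\xi\in\Xi_j$, the bound on the Gaussian density gives $\E\psi(\langle c_k,\xi\rangle)\le a\,d^{0.51}=d^{-0.03}$. The coordinates of $\sum_kc_k$ are Gaussian with variance at most $M/d\lesssim1$. By (F4),
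\[
\E\sup_{\xi\in\Xi_j}\sum_k\psi(\langle c_k,\xi\rangle)\le Md^{-0.03}+\frac{d^{0.27}}a\,\E\Big\|\sum_kc_k\Big\|_\infty\lesssim d^{0.97}.
\]
By Markov's inequality and a union bound, with probability $1-o(1)$ the supremum is at most $d^{0.99}/4$ for all $j$. Then, for each $\xi\in\Xi_j$, at most $d^{0.99}/2$ columns of type $j$ have $|\langle c_k,\xi\rangle|\le a$. Consequently, for every regular $S$,
\begin{equation}\label{eq:smallball}
\|(G|_S)^T\xi\|_1\ge d^{0.45}/2\qquad\text{whenever }S_j\ne\emptyset\text{ and }\xi\in\Xi_j .
\end{equation}

The rows of zero load vanish on $S$ and can be ignored. By the separating hyperplane theorem, $v$ exists provided that every $S$-supported $\xi$ with $\|\xi\|_2=1$ satisfies
\[
\langle\xi,e\rangle\le d^{-0.1}\|(G|_S)^T\xi\|_1+L^{-2}\|\xi\|_1 .
\]
The left side is at most $d^{0.26}$, so this holds if $\|\xi\|_1>d^{0.27}$. Suppose that $\|\xi\|_1\le d^{0.27}$. Some node $f$ of positive load has $\sum_i\xi_{f,i}^2\ge d^{-0.001}$, and some type $j$ with $S_j\ne\emptyset$ has $p_{fj}\ge d^{-0.001}$. Then $\xi\in\Xi_j$, and \eqref{eq:smallball} completes the proof.
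\end{proof}

\begin{theorem}\label{thm:ub}
If the list system is $(2^{3L},L^{-6})$-sound, then $\herdisc(A)\le4K+1$ with probability $1-o(1)$.
\end{theorem}
\begin{proof}
With probability $1-o(1)$, Lemmas~\ref{lm:defect} and~\ref{lm:repair} apply, and all entries of $G$ are at most $d^{-1/2}\log d$ in absolute value. Let $S_0$ be any set of columns. Let $S\subseteq S_0$ be the regular set obtained by deleting the types that have fewer than $d^{0.99}$ columns in $S_0$. Take the tolerances of $S$, take $x$ and $e$ from Lemma~\ref{lm:defect}, and take $v$ from Lemma~\ref{lm:repair}. (If $S$ is empty, these steps are vacuous.) Define $z\in[-1,1]^{S_0}$ by
\[
z=\frac{x-v}{1+d^{-0.1}}\ \text{ on }S,\qquad z=0\ \text{ on }S_0\setminus S .
\]
Then $|(G|_{S_0}z)_{f,i}|\le\epsilon_f+L^{-2}$ for all $f,i$, and
\[
\sum_t(1-z_t^2)\le4d^{-0.1}n_1+n_0d^{0.99}\lesssim d^{0.99}.
\]

Round the coordinates of $z$ independently to signs, preserving their means. In each row of $G$, the rounding error has variance $\lesssim d^{-0.01}$, and its summands are $\lesssim d^{-1/2}$ in absolute value. By Bernstein's inequality, it exceeds $L^{-2}$ in absolute value with probability at most $2\exp(-d^{0.005})$. The number of rows of $G$ is $\lesssim d$. So some coloring of $S_0$ has error at most $\epsilon_f+2L^{-2}$ in every row $(f,i)$. The theorem now follows from \eqref{eq:norm}.
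\end{proof}

\section{Lower Bounds on Discrepancy}\label{sec:lb}

\begin{theorem}\label{thm:lb}
If the list system is complete, then with probability at least $0.95$ we have $\herdisc(A)=\Omega(L^{3/2})$ and $\specLB(A)=\Omega(L)$.
\end{theorem}
\begin{proof}
Let $S$ consist of all columns whose type is in $J^*$, and let $s=|S|$. Each neighbor of $J^*$ has load $\lambda_0$, and all other items have load $0$. So each tree either has no load, or has load $\lambda_0$ along a single root-to-leaf path and none elsewhere. Let $k$ be the number of these loaded paths. Summing \eqref{eq:load} over the nodes of one depth gives $s=\lambda_0kd$. The number of rows of $G$ with positive load is $r=Lkd\ge2s$.

For a fixed coloring $x$ of $S$, these $r$ coordinates of $G|_Sx$ are independent $N(0,\lambda_0)$ variables. A standard Gaussian $z$ has $\E e^{-4|z|}\le\sqrt{2/\pi}/4$. Hence
\[
\Pr\Big[\|G|_Sx\|_1\le\tfrac14r\sqrt{\lambda_0}\Big]\le\Big(\tfrac e4\sqrt{2/\pi}\Big)^r\le0.55^r .
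\]
There are at most $2^{r/2}$ colorings, so with probability $1-o(1)$ this happens for none of them. Averaging \eqref{eq:norm} over the $kd$ choices of a loaded path and an index $i$ gives
\[
\disc(A|_S)\ge\tfrac14L\sqrt{\lambda_0}=\Omega(L^{3/2}).
\]

For the spectral bound, note that the variances in $G|_S$ are at most $1/d$. They sum to $L$ in each column and to at most $\lambda_0$ in each row. By (F3) and Markov's inequality, $\|G|_S\|_2=O(\sqrt L)$ with probability at least $0.99$. By Chebyshev's inequality, $\|G|_S\|_{HS}^2\ge sL/2$ with probability $1-o(1)$. Theorem~\ref{thm:ri} then gives $S'\subseteq S$ with $|S'|=\Omega(s)$ and $\sigma_{\min}(G|_{S'})^2\ge L/8$.

Let $P$ be the diagonal matrix of the uniform distribution on the rows of $A$ that belong to loaded paths. Averaging over the signs $\alpha$ shows that $\|P^{1/2}A|_{S'}x\|_2^2=\|G|_{S'}x\|_2^2/(kd)$ for every $x$. Therefore
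\[
\specLB(A)^2\ge\frac{|S'|\,L}{8kd}=\Omega(\lambda_0L)=\Omega(L^2).\qedhere
\]
\end{proof}

\section{The Reduction}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Construct the list system of Lemma~\ref{lm:pcp}. If it has no types, the formula is unsatisfiable and we output a zero matrix. Otherwise, let $L=\lfloor\frac13\log R\rfloor=\Theta(T\log N/q^2)$, and let $n_0=N^{\Theta(qT)}$ bound both $R$ and the size of the system. Then $\log n_0=\Theta(q^3L)$, so $2^{3L}\le n_0\le2^{L^2}$ for large $N$.

Write $T=\tau q^6$, where $\tau\ge C_0\log\log N$. Then $\ln(1/\delta)=\Omega(\tau)$, while $\ln L\le\ln\tau+3\ln\log N$. Hence $\delta\le L^{-6}$ if $C_0$ is large enough. Theorem~\ref{thm:ub} now applies to unsatisfiable formulas, and Theorem~\ref{thm:lb} to satisfiable ones.

Pad $A$ with zeros to an $n\times n$ matrix, where $n=n_0^{\Theta(1)}$. Then $L=\Theta(q^{-3}\log n)$. In time polynomial in $n$ we can sample the Gaussians so accurately that, with probability $1-o(1)$, every entry of $A$ is computed to within $n^{-2}$. Such errors change $\herdisc$ and $\specLB$ by at most $1/n$. The bounds on $\hvecdisc$ and $\detLB$ follow from \eqref{eq:chain}.
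\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:chain}, all three quantities are $O(1)$ in the unsatisfiable case of Theorem~\ref{thm:reduction}. So if $\rho(n)$ exceeds a sufficiently large constant multiple of $q^{9/2}$, an approximation algorithm as in the statement decides 3SAT in randomized time $N^{O(qT)}$.

For (a), use Theorem~\ref{thm:dhk} and $T=\lceil C_0q^6\log\log N\rceil$. The running time is $N^{(\log\log N)^{O(1)}}$. Since $n\ge N$, we have $q\le(\log\log n)^{O(1)}$.

For (b), use Theorem~\ref{thm:dhk} and $T=\lceil N^{\varepsilon/2}\rceil$. The running time is $2^{O(N^\varepsilon)}$. Since $\log n\ge N^{\varepsilon/2}$, we have $\log\log N\le2\log\log\log n$ for large $N$, and so $q\le(\log\log\log n)^{O(1)}$.

For (c), take $q=O(1)$ and $T=\lceil C_0q^6\log\log N\rceil$. The running time is $N^{O(\log\log N)}$.
\end{proof}

\section{Conclusion}

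The smallest width of an enclosing ellipsoid is, up to triply logarithmic factors, the best polynomial time estimate of hereditary discrepancy, of hereditary vector discrepancy, and of the determinant lower bound, unless $\mathsf{NP}$ has randomized subexponential time algorithms. Under the Sliding Scale Conjecture it is the best up to constants.

Three questions remain. The first is whether optimality up to a constant can be proved without that conjecture. The second is whether $\mathsf{NP}\not\subseteq\mathsf{BPP}$ suffices as the hardness assumption. The construction of Section~\ref{sec:matrix} takes polynomial time, so both would follow from a polynomial time reduction from 3SAT to list systems that are either complete or $(N^{\Omega(1)},(\log N)^{-7})$-sound. The third concerns set systems. Our matrices have entries of many different sizes, and we do not know whether the same lower bounds hold for matrices with entries in $\{0,1\}$.

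\end{document}
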